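\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{maintheorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Kos}{Kos}
\newcommand{\fm}{\mathfrak m}
\newcommand{\bC}{\mathbb C}
\newcommand{\bH}{\mathbb H}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
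\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}

\begin{document}

\title[Weierstrass preparation theorem and zero-cycles]{Weierstrass preparation theorem and zero-cycles over fields of power series}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Weierstrass preparation theorem for arbitrary projective schemes over $k((x_1,\ldots,x_n))$ in characteristic zero: the coefficients of the equations can be made algebraic in one variable without changing the index. It follows that every hypersurface of degree $d$ in more than $d^n$ variables over $\bC((x_1,\ldots,x_n))$ has a zero-cycle of degree one. More generally, the fraction field of an excellent henselian local domain of dimension $n$ has the property $C^0_{i+n}$ of Kato and Kuzumaki if the residue field is $C_i^0$ and of characteristic zero.
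\end{abstract}

\maketitle

\setcounter{section}{-1}
\section{Introduction}

The Weierstrass preparation theorem turns certain questions on power series in $n$ variables into questions on polynomials over power series in $n-1$ variables. Choi, Dai, Lam and Reznick \cite{cdlr} used it to show that $\bC((x,y))$ has u-invariant $4$. Harbater, Hartmann and Krashen \cite{hhk1,hhk2} extended it to curves over complete discrete valuation rings. Cuong \cite{cuong} studied the ring extensions $A\subseteq B$ in which every element of $B$ is an element of $A$ times a unit, and compared the u-invariants of their fraction fields. These applications treat one coefficient at a time, so they concern diagonal forms. They also resist induction on $n$. One gets $u(k((x_1,\ldots,x_n)))\le u(k((x_1,\ldots,x_{n-1}))(x_n))$ \cite[Corollary 4.4]{hu}, but the next step involves systems of forms, which cannot be diagonalized.

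Behind these results lies an old problem. A field is $C_i$ if every form of degree $d$ in more than $d^i$ variables over it has a nontrivial zero \cite{lang}. The fields $\bC(x_1,\ldots,x_n)$ and $\bC((x_1))\cdots((x_n))$ are $C_n$ \cite{lang,nagata,greenberg}, and one asks the same of the fraction field $\bC((x_1,\ldots,x_n))$ of the power series ring. Kato and Kuzumaki \cite{kk} introduced the version for zero-cycles: a field is $C_i^0$ if, over each of its finite extensions, every such hypersurface has a zero-cycle of degree one. Their conjecture predicts that $\bC((x_1,\ldots,x_n))$ is $C_n^0$. The conjecture is known for complex function fields and for iterated Laurent series over them \cite{izq,gk}. For power series in several variables, earlier work concerns mainly quadratic forms and Brauer groups in small dimension \cite{ctop,hhk2,hu}. We know of no bound of this shape in the literature for general forms when $n\ge3$.

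Our aim is to prove this prediction in every dimension and every degree.

\begin{maintheorem}
Let $A$ be an excellent henselian local domain of dimension $n$ whose residue field has characteristic zero and is $C_i^0$. Then every extension of transcendence degree $m$ of the fraction field of $A$ is $C^0_{i+n+m}$. In particular, a hypersurface of degree $d$ in more than $d^n$ variables over $\bC((x_1,\ldots,x_n))$ has a zero-cycle of degree one.
\end{maintheorem}

No smoothness is assumed, and the bound $d^n$ is sharp for every prime $d$. We do not obtain rational points. The theorem comes from a statement on all projective schemes: their index does not change under a small adic perturbation that respects the algebraic relations among the coefficients (Theorem \ref{cont}). For $n=1$ compare Gabber, Liu and Lorenzini \cite{gll}, who compute the index from the closed fiber of a regular model. For $n\ge2$ a closed point need not extend to a finite multisection, and the precision that Hensel's lemma requires depends on the point. We replace the point by a zero-cycle for which one fixed precision suffices. The replacement is made by repeated linkage, a way of moving cycles used by Hironaka \cite{hir} and Benoist \cite{benoist} for other purposes. What is new is a choice of links that gives a uniform vanishing theorem.

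The paper is organized as follows. Section \ref{s1} contains the forms of Hensel's lemma and of Weierstrass division that we need. The vanishing theorem is proved in Section \ref{s2}, and the moving lemma in Section \ref{s3}. In Section \ref{s4} we deduce the Weierstrass preparation theorem for the index (Theorem \ref{prep}). Section \ref{s5} proves the theorem above, with a version for systems of forms, and gives applications to u-invariants and Brauer groups.

All rings are commutative. The index $\ind Y$ of a scheme of finite type over a field $F$ is the greatest common divisor of the degrees of its closed points, and $\ind\emptyset=0$. It divides $\dim_FB$ whenever $Y$ has a point with values in a finite $F$-algebra $B$.

\section{Weierstrass division and approximation of subrings}
\label{s1}

Instead of preparing one power series, we prepare a finitely generated ring of them. This keeps track of all relations among the coefficients of a system of equations.

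\begin{notation}\label{not}
In Sections \ref{s1}--\ref{s4}, $(R,\fm)$ is an excellent henselian regular local ring containing $\bQ$, of dimension $n\ge1$, with fraction field $K$ and residue field $k$. Only the case $R=k[[x_1,\ldots,x_n]]$ is needed in Section \ref{s5}.
\end{notation}

\begin{definition}
Let $\Lambda\subseteq R$ be a finitely generated $\bQ$-subalgebra and let $0\ne\epsilon\in R$. An \emph{$\epsilon$-approximation} of $\Lambda$ is a ring homomorphism $\varphi:\Lambda\to R$ with $\varphi(a)-a\in\epsilon R$ for all $a\in\Lambda$. A statement holds for \emph{sufficiently close} approximations if, for some $\epsilon\neq0$, it holds for all $\epsilon$-approximations.
\end{definition}

We first record a uniform Hensel lemma in the spirit of Elkik \cite{elkik}. Fix $0\ne\delta\in\fm$ and a sequence $(B_\nu)$ of finite torsion-free $R$-algebras. A sequence $b_\nu\in B_\nu[1/\delta]$ is \emph{bounded} if $\delta^cb_\nu\in B_\nu$ for some $c$ and all $\nu$. It \emph{tends to zero} if for every $c$ we have $b_\nu\in\delta^cB_\nu$ for almost all $\nu$. For sequences of maps these terms are meant pointwise.

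\begin{lemma}\label{hensel}
Let $\Gamma_0\to\Gamma$ be a smooth homomorphism of finitely generated $\bQ$-algebras. Let $t_\nu:\Gamma\to B_\nu[1/\delta]$ be a bounded sequence of homomorphisms, and let $s_\nu:\Gamma_0\to B_\nu[1/\delta]$ be homomorphisms such that $s_\nu-t_\nu|_{\Gamma_0}$ tends to zero. Then for almost all $\nu$ there are extensions $t'_\nu:\Gamma\to B_\nu[1/\delta]$ of $s_\nu$ such that $t'_\nu-t_\nu$ tends to zero.
\end{lemma}

\begin{proof}
Let $\mathbf B$ be the ring of bounded sequences modulo the sequences that are eventually zero. Let $\mathbf B^+$ be the image of $\prod B_\nu$ and let $\mathfrak I\subseteq\delta\mathbf B^+$ be the ideal of $\mathbf B$ of sequences tending to zero. The pairs $(B_\nu,\delta B_\nu)$ are henselian. Hence so are $(\mathbf B^+,\delta\mathbf B^+)$ and $(\mathbf B^+,\mathfrak I)$. By Gabber's criterion \cite[Tag 09XI]{stacks}, being henselian depends only on the ideal as a ring without unit. So $(\mathbf B,\mathfrak I)$ is henselian.

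View $\mathbf B$ as a $\Gamma_0$-algebra through $(s_\nu)$. Then $(t_\nu)$ gives a $\Gamma_0$-homomorphism $\Gamma\to\mathbf B/\mathfrak I$. It lifts to $\mathbf B$ by smoothness \cite[Tags 07M7, 09XI]{stacks}. As $\Gamma$ is finitely presented, the lift is represented by $\Gamma_0$-homomorphisms $t'_\nu$ for almost all $\nu$.
\end{proof}

\begin{lemma}\label{extend}
Let $\Lambda\subseteq\Lambda'\subseteq R$ be finitely generated $\bQ$-subalgebras and let $0\neq\epsilon\in R$. Every sufficiently close approximation of $\Lambda$ extends to an $\epsilon$-approximation of $\Lambda'$.
\end{lemma}

\begin{proof}
By generic smoothness there is $0\neq g\in\Lambda'$ such that $\Gamma=\Lambda'[1/g]$ is smooth over $\Lambda$. Let $\delta\in\fm$ be a nonzero multiple of $g\epsilon$. Suppose that for every $\nu$ some $\delta^\nu$-approximation $s_\nu$ has no extension as required. Apply Lemma \ref{hensel} with $B_\nu=R$ and with $t_\nu$ the inclusion. For large $\nu$ we have $t'_\nu(a)-a\in\delta R$ for all $a$ in a finite set of generators of $\Lambda'$, hence for all $a\in\Lambda'$. This is a contradiction.
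\end{proof}

\begin{proposition}\label{division}
Let $R=k[[x_1,\ldots,x_n]]$, let $\Lambda\subseteq R$ be a finitely generated $\bQ$-subalgebra and let $0\ne\epsilon\in R$. After a linear change of variables, $\Lambda$ has an $\epsilon$-approximation whose values are integral over $k[[x_1,\ldots,x_{n-1}]][x_n]$.
\end{proposition}

\begin{proof}
By Noether normalization, $\Lambda$ is finite over a polynomial subring $\Lambda_0=\bQ[a_1,\ldots,a_e]$. By Lemma \ref{extend} there is $\epsilon_0\neq0$ such that every $\epsilon_0$-approximation of $\Lambda_0$ extends to an $\epsilon$-approximation of $\Lambda$. Choose the variables so that $\epsilon_0$ is regular in $x_n$. Send each $a_i$ to its remainder under Weierstrass division by $\epsilon_0$, and extend to $\Lambda$.
\end{proof}

\section{Chains of Koszul complexes}
\label{s2}

This section proves the vanishing theorem behind the moving lemma. Its point is that the bound depends only on a few integers. We call a sheaf or a complex \emph{acyclic} if its (hyper)cohomology vanishes in all positive degrees. For a section $s$ of a vector bundle, $I(s)$ is the ideal of its zero scheme and $\Kos(s)$ is its Koszul complex, placed in degrees $\le0$.

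\begin{notation}\label{kos}
Fix integers $D,\Delta\ge1$. For $h>D$ define a vector bundle $Q_h$ of rank $D$ on $\bP^D_\bQ$ by
\[
0\to\cO(-h-1)^{h-D}\to\cO^{h}\to Q_h\to0.
\]
The first map multiplies polynomials in $t$ of degree $<h-D$ by $\sum_{i=0}^DT_i^{h+1}t^i$, where the $T_i$ are the coordinates. It is injective on every fiber. (This is a pullback of a Schwarzenberger bundle.)

Let $P$ be a Noetherian scheme of dimension at most $\Delta$, with a line bundle $\cA$ and a morphism $\psi:P\to\bP^D_\bQ$. Put $\cN=\psi^*\cO(1)$ and $\cF(a,b)=\cF\otimes\cA^a\otimes\cN^b$. A \emph{system of type $h$} is an $h$-tuple $f$ of sections of $\cO(h,h)$. We write $\bar f$ for the induced section of $\cV_h=(\psi^*Q_h)(h,h)$. There is an exact sequence
\begin{equation}\label{V}
0\to\cO(h,-1)^{h-D}\to\cO(h,h)^h\to\cV_h\to0.
\end{equation}
\end{notation}

On the zero scheme of $\bar f$, the system $f$ thus becomes a tuple of sections of $\cO(h,-1)$. The negative exponent of $\cN$ here is what we exploit.

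\begin{lemma}\label{easy}
Keep the notation of \ref{kos}.

(a) Let $\cF$ be coherent and let $\cG$ be a globally generated line bundle. If $\cF\otimes\cG^i$ is acyclic for $\Delta$ consecutive values of $i$, then it is acyclic for all larger $i$.

(b) Let $\cM$ be a line bundle such that $\cM(a,b)$ is acyclic for $a\ge1$, $b\ge0$. Let $E$ be a vector bundle on $\bP^D_\bQ$. Then $\psi^*E\otimes\cM(a,b)$ is acyclic for $a\geq1$ and $b\ge b(E)$, where $b(E)$ depends only on $E$ and $\Delta$.
\end{lemma}

\begin{proof}
A sheaf is acyclic if it has a left resolution whose first $\Delta$ terms are acyclic. For (a), use the Koszul complex of generating sections of $\cG$. For (b), pull back a resolution of $E$ by sums of line bundles.
\end{proof}

\begin{theorem}\label{vanish}
Given $D$, $\Delta$ and $h_0,\ldots,h_J>D$, there is an integer $a_*\ge0$ with the following property. Let $P,\cA,\psi$ be as in \ref{kos}, and let $\cM$ be a line bundle with $\cM(a,b)$ acyclic for $a\ge1$, $b\ge0$. Let $f^0,\ldots,f^J$ be systems of types $h_0,\ldots,h_J$ such that

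(a) $I(\bar f^j)\subseteq I(f^{j+1})$ for $0\le j<J$;

(b) $I(f^0)+\cdots+I(f^J)=\cO_P$.

\noindent Then $\Kos(f^J)\otimes\cM(a,-1)$ is acyclic for all $a\ge a_*$.
\end{theorem}

\begin{proof}
Call a complex $\cF$ \emph{good} if for every vector bundle $E$ on $\bP^D_\bQ$ the complex $\cF\otimes\psi^*E\otimes\cM(a,0)$ is acyclic for all $a$ above a threshold. Here and below, thresholds may depend only on $E$, $D$, $\Delta$ and the $h_j$. Call a bounded complex \emph{standard} if it lies in degrees $\le0$ and its terms are finite sums of bundles $\psi^*E'\otimes\cA^i$, with $E'$ and $i$ determined by $D$, $\Delta$ and the $h_j$. Filtering a standard complex by its terms shows that its tensor product with a good complex is good.

Put $\cC_j=\Kos(f^j)\otimes\cdots\otimes\Kos(f^J)$. By (b), $\cC_0$ is exact, hence good. We show that if $\cC_j$ is good, then so is $\cC_{j+1}$. The theorem follows by taking $E=\cO(-1)$ for $\cC_J$. Write $f=f^j$, $h=h_j$ and $\cC=\cC_{j+1}$.

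\smallskip
\noindent\emph{Step 1: the complex $\cF=\cC\otimes\Kos(\bar f)$ is good.}
The dual of \eqref{V} makes $\Kos(\bar f)$ a subcomplex of $\Kos(f)$. The usual filtration of the exterior powers of an extension is compatible with the Koszul differential. So the quotient complex is filtered by sums of copies of $\Kos(\bar f)(-ih,i)[i]$ with $1\le i\le h-D$. Hence $\cC_j/\cF$ is filtered by sums of copies of $\cF(-ih,i)[i]$.

Fix $E$ and put $\cF'=\cF\otimes\psi^*E\otimes\cM$. For $q\geq1$, the long exact sequences show that $\bH^q(\cF'(a,b))=0$ as soon as
\[
\bH^q(\cC_j\otimes\psi^*E\otimes\cM(a,b))=0
\quad\text{and}\quad
\bH^{q-1+i}(\cF'(a-ih,b+i))=0
\]
for $1\le i\le h-D$. Note that $q-1+i\ge1$. Since $\cF$ is standard, Lemma \ref{easy}(b) gives thresholds $a_1,b_1$ such that $\cF'(a,b)$ is acyclic for $a\ge a_1$, $b\ge b_1$. As $\cC_j$ is good, descending induction on $b$ now gives a threshold in $a$ for each value of $b$. The case $b=0$ is the assertion.

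\smallskip
\noindent\emph{Step 2: the complex $\cC$ is good.}
We use a tensor nilpotence argument of the kind found in \cite{thomason}. Removing the term of degree zero from $\Kos(\bar f)$ and shifting gives a standard complex $\cJ$ and a triangle $\cJ\to\cO_P\to\Kos(\bar f)$. Consider the induced maps
\[
u_i:\cC\otimes\cJ^{\otimes(i+1)}\to\cC\otimes\cJ^{\otimes i},\qquad 0\le i\le\Delta.
\]
Their cones $\cF\otimes\cJ^{\otimes i}$ are good by Step 1. So after tensoring with $\psi^*E\otimes\cM(a,0)$, with $a$ above a threshold, each $u_i$ is surjective on $\bH^q$ for all $q\ge1$.

By (a), the local components of $\bar f$ lie in $I(f^{j+1})$, so they act on $\cC$ by locally null-homotopic maps. Therefore $\cC\to\cC\otimes\Kos(\bar f)$ is locally split injective, and each $u_i$ is zero on cohomology sheaves. This remains true after tensoring with a vector bundle. Thus $u_i$ raises by one the filtration on hypercohomology given by the spectral sequence $H^p(P,\mathcal H^{q-p})\Rightarrow\bH^q$. Since $0\le p\le\Delta$, the composite $u_0\cdots u_\Delta$ is zero on $\bH^q$. It is also surjective for $q\ge1$, so its target vanishes.
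\end{proof}

\section{Linkage and a moving lemma}
\label{s3}

We now construct chains to which Theorem \ref{vanish} applies. We begin by recalling linkage, with the codimension $D\ge1$ fixed.

Call an ideal $I$ of a regular local ring $O$ \emph{admissible} if $I=O$, or if $I$ has height $D$ and $O/I$ is Cohen--Macaulay. A sequence $g$ of $D$ elements is admissible if $(g)$ has height at least $D$, the unit ideal having infinite height. If $I$ and $g\subseteq I$ are admissible, the ideal $I'=(g):I$ is a \emph{link} of $I$. By Peskine and Szpiro \cite{ps}, $I'$ is admissible, $(g):I'=I$, and $I'/(g)\simeq\operatorname{Ext}^D_O(O/I,O)$. Moreover, let $F$ be a free resolution of $O/I$ of length $D$. Then $I'$ is generated by $g$ and the entries of the last component of a comparison map $\Kos(g)\to F$.

Let $O\to O'$ be a local homomorphism of regular local rings under which $g$ stays admissible. By the acyclicity lemma, $F\otimes O'$ is a resolution of $O'/IO'$. So $IO'$ is admissible and
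\begin{equation}\label{base}
((g):I)O'=(g)O':IO'.
\end{equation}

Let $\lambda(I)\in\mathbb N\cup\{\infty\}$ be the least number of links leading from $I$ to the unit ideal. The next lemma says that a general link is optimal. It is a variant of results of Huneke and Ulrich \cite[Section 2]{hul}, and we prove the form that we need.

\begin{lemma}\label{link}
Let $I=(u_1,\ldots,u_w)\subseteq O$ be admissible with $\lambda(I)\le t<\infty$.

(a) If $O\to O'$ is a local homomorphism of regular local rings and $IO'$ has height at least $D$, then $IO'$ is admissible and $\lambda(IO')\le t$.

(b) If $t\ge1$, there is a nonempty open subset $\mathcal U$ of the space of $D\times w$ matrices over the residue field of $O$ with the following property. If a matrix $M$ over $O$ reduces into $\mathcal U$ and $Mu$ is admissible, then $\lambda((Mu):I)\le t-1$.
\end{lemma}

\begin{proof}
We use induction on $t$. Assertion (a) is trivial when $I=O$, and in particular when $t=0$. Let $t\geq1$, and choose $M_0$ with $M_0u$ admissible and $\lambda((M_0u):I)\le t-1$. Let $U$ be a $D\times w$ matrix of variables and put $I_U=(Uu):IO[U]$. Let $O_1$ be the localization of $O[U]$ at the maximal ideal $(\fm_O,U-M_0)$.

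Under the surjection $O_1\to O$, $U\mapsto M_0$, any lift of an admissible sequence is admissible. By \eqref{base} we can therefore lift, one link at a time, a chain from $(M_0u):I$ to the unit ideal. This gives a chain of at most $t-1$ links from $I_UO_1$ to the unit ideal. It extends over an open neighborhood in $\Spec O[U]$ on which $Uu$ is admissible. Let $\mathcal U$ be the closed fiber of this neighborhood.

Now let $O\to O'$ be as in (a), and let $M$ be a matrix over $O'$ which reduces into $\mathcal U$ and for which $Mu$ is admissible. Localize the map $O[U]\to O'$, $U\mapsto M$, and apply \eqref{base} and (a) for $t-1$. We find that $IO'$ is admissible and $\lambda((Mu):IO')\le t-1$. For $O'=O$ this is (b).

For (a) it remains to find one such $M$ when $I\ne O$. The ideal $\fm_{O'}IO'$ has height at least $D$. By prime avoidance for cosets \cite[Exercise 16.8]{mat}, we can add elements of this ideal to the entries of $M_0u$, one after another, to obtain a regular sequence. This sequence is $Mu$ with $M\equiv M_0\bmod\fm_{O'}$.
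\end{proof}

\begin{notation}\label{model}
Let $\cX\subseteq\bP^N_R$ be a regular closed subscheme whose components all dominate $\Spec R$, with generic fiber $X$ of pure dimension $r$. Put $\cA=\cO_{\cX}(1)$. Let $\cL$ be a line bundle on $\cX$ and let $0\ne\delta\in R$. We assume:

(a) $\cL$ is generated by $r+1$ sections;

(b) $\cA^a\otimes\cL^b$ is acyclic for all $a\ge1$, $b\ge0$;

(c) there are maps $\alpha:\cA\to\cL$ and $\beta:\cL\to\cA$ with $\alpha\beta=\delta$.

\noindent Let $\widetilde\cX$ be the Jouanolou device of $\cX$. This is the affine scheme of idempotent $(N+1)\times(N+1)$ matrices of rank one whose image is a point of $\cX$. It is an affine bundle over $\cX$.
\end{notation}

The moving lemma replaces a closed point of $X$ by a multisection of $\widetilde\cX$ with poles of bounded order.

\begin{theorem}\label{move}
There is an integer $c$, depending only on $n$ and $r$, with the following property. In the situation of \ref{model}, let $z$ be a closed point of $X$. Then there are a finite torsion-free $R$-algebra $B$ with
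\[
\rank B\equiv\pm\deg z\pmod{\deg X}
\]
and a matrix in $\widetilde\cX(B[1/\delta])$ whose entries lie in $\delta^{-c}B$.
\end{theorem}

\begin{proof}
Put $P=\cX\times_R\bP^{2n}_R$, $D=r+2n$ and $\Delta=D+n=\dim P$. For now let $c\ge1$ be arbitrary. The integers $e_j$, $h_j$ and $J$ defined below depend only on $n$ and $r$, and not on $c$. We fix $c$ in Step 4.

\smallskip
\noindent\emph{Step 1: the initial subscheme.}
Let $Z_0$ be a projective resolution of the closure of $z$ in $\cX$ \cite{temkin}. Its closed fiber has dimension at most $n-1$ and tangent spaces of dimension at most $n$. In a projective embedding, the secant lines and tangent spaces of this fiber sweep out a set of dimension at most $2n-1$. So a general linear projection embeds the fiber in $\bP^{2n}_k$. By properness and Nakayama's lemma, a lift of the projection embeds $Z_0$ in $\bP^{2n}_R$. Together with $Z_0\to\cX$, this makes $Z_0$ a regular subscheme of $P$ of codimension $D$.

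Put $\cN=\cL^c\boxtimes\cO(\mu)$ with $\mu\geq1$. By \ref{model}(a), it is the pullback of a very ample bundle on $\bP^r_\bQ\times\bP^{2n}_\bQ$, which has dimension $D$. Hence $\cN=\psi^*\cO(1)$ for some $\psi:P\to\bP^D_\bQ$, and we are in the situation of \ref{kos}. The bundle $\cO(1,1)$ is very ample, and $\cO(a,b)$ is acyclic for $a\ge1$, $b\ge0$.

For $Z\subseteq P$ put $\omega_Z=\mathcal Ext^D(\cO_Z,\cO_P)$. We claim that for large $\mu$ the sheaves $I_{Z_0}(a,b)$ and $\omega_{Z_0}(a,b)$ are acyclic for all $a,b\ge1$. By Lemma \ref{easy}(a) it suffices to treat the finitely many pairs with $1\le a,b\le\Delta$. Let $\rho:P\to\bP^{2n}_R$ be the projection and let $\cG=\cA^a\otimes\cL^{bc}$. By \ref{model}(b), $\cG$ has no higher direct images under $\rho$. The map $\rho_*\cG\to\rho_*(\cG|_{Z_0})$ is onto, because $\cG$ is globally generated and $\rho$ embeds $Z_0$. So $I_{Z_0}\otimes\cG$ has no higher direct images, and neither has $\omega_{Z_0}\otimes\cG$. The claim follows from Serre vanishing on $\bP^{2n}_R$. Fix such a $\mu$.

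\smallskip
\noindent\emph{Step 2: one link.}
We construct Cohen--Macaulay subschemes $Z_j\subseteq P$ of pure codimension $D$, possibly empty, and integers $e_j$ such that
\begin{itemize}
\item[$(*)$] $I_{Z_j}$ and $\omega_{Z_j}$ are locally generated by $e_j$ elements, and their twists by $(a,b)$ are acyclic for all $a,b\ge e_j$.
\end{itemize}
By Step 1 we can take $e_0=D$. Given $Z_j$, put $h=h_j=e_j+\Delta$. By Castelnuovo--Mumford regularity, $I_{Z_j}(h,h)$ is generated by a finite-dimensional $\bQ$-vector space $H$ of sections. Let $S$ be a finite set of closed points of $P$, to be specified in Step 3. We choose a system $f=f^j\in H^h$ such that:
\begin{enumerate}
\item[(i)] $I(f)=I_{Z_j}$;
\item[(ii)] the zero scheme of $\bar f$ has codimension at least $D$;
\item[(iii)] $\lambda((I(\bar f):I_{Z_j})_x)<\lambda(I_{Z_j,x})$ for all $x\in S$ with $0<\lambda(I_{Z_j,x})<\infty$.
\end{enumerate}

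Condition (i) can be checked on the closed fiber. At each point it fails in codimension at least $h-e_j+1>\Delta$, so it holds for general $f$. For (iii), write $f=Gu$, where $u$ is a basis of $H$ and $G$ is a rational matrix. Near $x$ we have $\bar f=\Pi Gu$, where the $D\times h$ matrix $\Pi$ has rank $D$ at $x$. So for general $G$ the matrix $\Pi G$ reduces into the open set of Lemma \ref{link}(b). Here we use that a nonzero polynomial over any extension of $\bQ$ is nonzero at a general rational point. Thus on a dense open subset of $H^h$, (i) holds and (ii) implies (iii).

It remains to see that (ii) holds on a Zariski dense set. Let $V$ be the total space of $\cO(h,-1)^{h-D}$ over $P\setminus Z_j$. By \eqref{V}, its tautological section gives sections $g_1,\ldots,g_h$ of $\cO(h,h)$ on $V$. The subscheme $\{f_1=g_1,\ldots,f_h=g_h\}$ of $V$ maps isomorphically onto the zero scheme of $\bar f$ in $P\setminus Z_j$. The space $H$ has no base points on $V$. So, given $f_1,\ldots,f_{i-1}$, the equation $f_i=g_i$ cuts every component of the preceding intersection properly when $f_i$ avoids finitely many proper affine subspaces of $H$. The systems so obtained are Zariski dense. For them the subscheme has codimension at least $h$ in $V$, so its image has codimension at least $D$ in $P$.

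Define $Z_{j+1}$ by the ideal $I(\bar f):I_{Z_j}$. Linkage gives exact sequences
\begin{gather}
0\to I(\bar f)\to I_{Z_{j+1}}\to\omega_{Z_j}\otimes\det\cV_h^\vee\to0,\label{l1}\\
0\to I(\bar f)\to I_{Z_j}\to\omega_{Z_{j+1}}\otimes\det\cV_h^\vee\to0.\label{l2}
\end{gather}
Here $\det\cV_h=\cO(Dh,\,Dh+(h+1)(h-D))$. The ideal $I(\bar f)$ is resolved by the bundles $(\psi^*\bigwedge^iQ_h^\vee)(-ih,-ih)$, $1\le i\le D$. By Lemma \ref{easy}(b), its twist by $(a,b)$ is acyclic once $a$ and $b$ exceed a bound depending only on $D$, $\Delta$ and $h$. Hence \eqref{l1} and \eqref{l2} give $(*)$ for $Z_{j+1}$, with $e_{j+1}$ depending only on $e_j$, $D$ and $\Delta$.

The generic fibers $(Z_j)_K$ are finite. By \eqref{l1}, the degrees of $(Z_j)_K$ and $(Z_{j+1})_K$ add up to the degree of $c_D(\cV_h)$ on $X\times\bP^{2n}_K$. Since $\cL\simeq\cA$ on $X$, \eqref{V} shows that this class is an integral polynomial in the two hyperplane classes. Its degree is therefore a multiple of $\deg X$, and
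\begin{equation}\label{degree}
\deg (Z_j)_K\equiv(-1)^j\deg z\pmod{\deg X}.
\end{equation}

\smallskip
\noindent\emph{Step 3: emptying the intersection.}
Put $\Sigma_j=Z_0\cap\cdots\cap Z_j$. Links are reversible, and a complete intersection is linked to the unit ideal. So $\lambda(I_{Z_j,x})\le j+1$ at every point $x$. Having constructed $Z_j$, choose a closed point on each irreducible component of $\Sigma_j$, and use these points as the set $S$ for the next $j+1$ links. By (iii), each of them is missed by some $Z_i$ with $i\le2j+1$. Hence $\dim\Sigma_{2j+1}<\dim\Sigma_j$ unless $\Sigma_j$ is empty. We do this for $j=0,1,3,7,\ldots$. As $\dim\Sigma_0=n$, we get $\Sigma_J=\emptyset$ for $J=2^{n+1}-1$.

\smallskip
\noindent\emph{Step 4: the matrix.}
The systems $f^0,\ldots,f^J$ satisfy the hypotheses of Theorem \ref{vanish} with $\cM=\rho^*\cO(\mu)$. The integer $a_*$ depends only on $n$ and $r$. We now fix $c=a_*+\Delta+1$. Since $\cM(a,-1)=\cA^a\otimes\cL^{-c}$, the complex $\cF=\Kos(f^J)\otimes\cA^c\otimes\cL^{-c}$ satisfies
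\[
\bH^i(\cF\otimes\cA^{-i-1})=0\qquad\text{for all }i\ge1.
\]
This is Theorem \ref{vanish} for $i\le\Delta$, and it holds by dimension for $i>\Delta$. The exact Koszul complex of the coordinates $y_0,\ldots,y_N$ then shows that
\[
(y_0,\ldots,y_N):\bH^0(\cF\otimes\cA^{-1})^{N+1}\to\bH^0(\cF)
\]
is onto. Lift the class of $\beta^c\in H^0(\cA^c\otimes\cL^{-c})$, apply $\Kos(f^J)\to\cO_{Z_J}$, and multiply by $\alpha^c$. We obtain $\tau_0,\ldots,\tau_N\in H^0(Z_J,\cA^{-1})$ with
\[
y_0\tau_0+\cdots+y_N\tau_N=\delta^c.
\]
The matrix $(\delta^{-c}y_i\tau_l)_{i,l}$ defines a morphism $Z_J[1/\delta]\to\widetilde\cX$. As $\widetilde\cX$ is affine, it is a point with values in $H^0(Z_J,\cO)[1/\delta]$. Let $B$ be the finite $R$-algebra $H^0(Z_J,\cO)$ modulo torsion. The products $y_i\tau_l$ define elements of $B$, and $\rank B=\deg(Z_J)_K$. We conclude by \eqref{degree}.
\end{proof}

\section{Weierstrass preparation theorem for the index}
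\label{s4}

The constant of Theorem \ref{move} is the same for all small perturbations of a model. We use this to transport zero-cycles from a perturbed scheme back to the given one. If $\cY$ is a scheme over $\Lambda\subseteq R$, we write $Y$ for its base change along the inclusion $\Lambda\subseteq K$, and $Y^\varphi$ for its base change along $\Lambda\xrightarrow{\varphi}R\subseteq K$.

\begin{theorem}\label{cont}
Let $R$ be as in \ref{not}, let $\Lambda\subseteq R$ be a finitely generated $\bQ$-subalgebra and let $\cY$ be a projective $\Lambda$-scheme. Then $\ind Y^\varphi=\ind Y$ for every sufficiently close approximation $\varphi$ of $\Lambda$.
\end{theorem}

\begin{proof}
By Lemma \ref{extend} we may enlarge $\Lambda$. So finitely presented data over $R$ may be assumed to come from $\Lambda$. Likewise, data over $K$ may be assumed to come from $\Lambda[1/\delta]$, for some $0\ne\delta\in\Lambda\cap\fm$ which we may replace by a multiple. A $\delta^2$-approximation maps $\delta$ to a unit multiple of $\delta$, so it extends to $\Lambda[1/\delta]\to R[1/\delta]$.

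\smallskip
\noindent\emph{Step 1: reduction to a smooth variety.}
Finitely many closed points compute $\ind Y$. They extend to points of $\cY$ with values in finite free $\Lambda[1/\delta]$-algebras. Hence $\ind Y^\varphi$ divides $\ind Y$.

By resolution and Noetherian induction, there are finitely many smooth connected projective $K$-varieties $X_i\to Y$ and a finite partition of $Y$ into locally closed subschemes, each of which lifts to some $X_i$. These data come from $\Lambda[1/\delta]$. So every closed point of $Y^\varphi$ lifts to a point of the same degree on some $X_i^\varphi$. Also $\ind Y$ divides $\ind X_i$. It therefore suffices to show, for $X=X_i$ and $\varphi$ sufficiently close, that $\ind X$ divides the degree of every closed point of $X^\varphi$.

\smallskip
\noindent\emph{Step 2: a model of $X$.}
Let $r=\dim X$ and choose a finite morphism $X\to\bP^r_K$. Normalize $\bP^r_R$ in $X$ and resolve by a blow-up centered in the singular locus \cite{temkin}. This gives a regular projective model $\cX$ of $X$ with a morphism to $\bP^r_R$. It carries a very ample bundle $\cA$ which agrees on $X$ with a positive power $\cL$ of the pullback of $\cO(1)$. By Serre vanishing and Lemma \ref{easy}(a), there is $a_0\geq1$ such that $\cA^a\otimes\cL^b$ is acyclic for $a\ge a_0$, $b\ge0$. Replace both bundles by their $a_0$-th powers and embed $\cX$ in $\bP^N_R$ by $\cA$. Then \ref{model}(a) and (b) hold. Clearing denominators in $\cA|_X\simeq\cL|_X$ gives \ref{model}(c).

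We may assume that $\cX\subseteq\bP^N_R$, the bundle $\cL$ with its generating sections, and $\alpha$, $\beta$ come from $\cX_\Lambda\subseteq\bP^N_\Lambda$. We may also assume that the ideal of $\cX_\Lambda$ is locally generated by $N-r$ elements. Finally, we may assume that over $\Lambda[1/\delta]$ it is smooth of relative dimension $r$ and agrees with the model used in Step 1.

\smallskip
\noindent\emph{Step 3: the perturbed model.}
Let $\varphi$ be a $\delta^2$-approximation and put $\cX^\varphi=\cX_\Lambda\otimes_{\Lambda,\varphi}R$. We check that it satisfies \ref{model}. The schemes $\cX^\varphi$ and $\cX$ agree modulo $\delta^2$, so they have the same closed points. At such a point $x$, the $N-r$ local equations of $\cX$ are part of a regular system of parameters of $\bP^N_R$. Those of $\cX^\varphi$ are congruent to them modulo $\fm_x^2$. Hence $\cX^\varphi$ is regular of dimension $n+r$ at $x$. Modulo $\delta$ it has dimension $n+r-1$, so $\delta$ is a nonzerodivisor on $\cX^\varphi$. As $\cX^\varphi$ is smooth over $R[1/\delta]$, all its components dominate $\Spec R$.

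Conditions (a) and (c) are inherited, after multiplying $\alpha$ by a unit. For (b), let $\cG=\cA^a\otimes\cL^b$ with $a\ge1$, $b\ge0$, and let $\cG^\varphi$ be the corresponding bundle on $\cX^\varphi$. The sheaf $\cG^\varphi/\delta\cG^\varphi=\cG/\delta\cG$ is acyclic. So $\delta$ acts surjectively on the finite $R$-modules $H^q(\cX^\varphi,\cG^\varphi)$ for $q\ge1$, and they vanish by Nakayama's lemma. Note also that $\deg X^\varphi=\deg X$, by flatness over $\Lambda[1/\delta]$.

\smallskip
\noindent\emph{Step 4: conclusion.}
Suppose that for every $\nu\ge2$ there are a $\delta^\nu$-approximation $\varphi_\nu$ and a closed point $z_\nu$ of $X^{\varphi_\nu}$ whose degree is not divisible by $\ind X$. Let $\Gamma$ be the coordinate ring of the Jouanolou device of $\cX_\Lambda[1/\delta]$. It is smooth over $\Gamma_0=\Lambda[1/\delta]$ and is generated over it by the matrix entries.

Theorem \ref{move}, applied to $\cX^{\varphi_\nu}$, gives finite torsion-free $R$-algebras $B_\nu$ and extensions $t_\nu:\Gamma\to B_\nu[1/\delta]$ of $\varphi_\nu$. The sequence $(t_\nu)$ is bounded because $c$ does not depend on $\nu$. Let $s_\nu:\Gamma_0\to B_\nu[1/\delta]$ be induced by the inclusion $\Lambda\subseteq R$. Then $s_\nu-t_\nu|_{\Gamma_0}$ tends to zero. By Lemma \ref{hensel}, $s_\nu$ extends to $\Gamma$ for large $\nu$. Thus $X$ has a point with values in $B_\nu\otimes_RK$, and $\ind X$ divides $\rank B_\nu$. But $\ind X$ divides $\deg X$, and $\rank B_\nu\equiv\pm\deg z_\nu\pmod{\deg X}$. This is a contradiction.
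\end{proof}

Combining Theorem \ref{cont} with Proposition \ref{division}, we obtain the preparation theorem.

\begin{theorem}\label{prep}
Let $k$ be a field of characteristic zero and let $\cY$ be a projective scheme over a finitely generated $\bQ$-subalgebra $\Lambda$ of $R=k[[x_1,\ldots,x_n]]$. After a linear change of variables, there is a homomorphism $\varphi:\Lambda\to R$ whose values are integral over $k[[x_1,\ldots,x_{n-1}]][x_n]$ and for which $\ind Y^\varphi=\ind Y$. \qed
\end{theorem}

\section{Zero-cycles on hypersurfaces and u-invariant}
\label{s5}

Theorem \ref{prep} applies to systems of forms, so it can be iterated. To include forms of different degrees we use the following variant of the $C_i$ property. All fields in this section have characteristic zero.

\begin{definition}
Let $\theta:\mathbb Z_{>0}\to[1,\infty]$ be a function, and consider systems of forms of degrees $d_1,\ldots,d_s$ in more than $\sum\theta(d_j)$ variables. A field is $T(\theta)$ if every such system over it has a nontrivial zero. It is $T^0(\theta)$ if, over each of its finite extensions, every such system defines a projective scheme of index one. We put $\theta_m(d)=d^m\theta(d)$.
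\end{definition}

For a prime $\ell$, let $F^{(\ell)}$ be the fixed field of a pro-$\ell$ Sylow subgroup of the absolute Galois group of $F$. The next lemma is standard; compare \cite{kk,leep}.

\begin{lemma}\label{sylow}
(a) A field $F$ is $C_i^0$ (resp.\ $T^0(\theta)$) if and only if every $F^{(\ell)}$ is $C_i$ (resp.\ $T(\theta)$).

(b) In that case every extension $E/F$ of transcendence degree $m$ is $C^0_{i+m}$ (resp.\ $T^0(\theta_m)$).
\end{lemma}

\begin{proof}
A system over $F^{(\ell)}$ is defined over a finite extension of $F$, and a scheme of index one over $F^{(\ell)}$ has a rational point. This gives the direct implication in (a).

An extension of transcendence degree $m$ of a $C_i$ field is $C_{i+m}$ \cite{lang,nagata}. Similarly, such an extension of a $T(\theta)$ field is $T(\theta_m)$. Indeed, for a finite extension one expands in a basis. For a simple transcendental extension one substitutes polynomials of large degree $e$ for the $N$ variables. This gives $N(e+1)$ unknowns and, for each $j$, $d_je+O(1)$ forms of degree $d_j$.

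Now assume that every $F^{(\ell)}$ is $C_i$ (resp.\ $T(\theta)$), and let $E'/E$ be finite. The algebraic closure of $F$ in $E'^{(\ell)}$ has a pro-$\ell$ absolute Galois group, so it contains a copy of $F^{(\ell)}$. Hence $E'^{(\ell)}$ is $C_{i+m}$ (resp.\ $T(\theta_m)$). So the schemes in question over $E'$ have index prime to every $\ell$. This proves (b), and for $E=F$ the converse in (a).
\end{proof}

In particular, $C_i$ implies $C_i^0$. We can now prove the main theorem.

\begin{theorem}\label{main}
Let $A$ be an excellent henselian local domain of dimension $n$ with residue field $k$ of characteristic zero. Let $E$ be an extension of transcendence degree $m$ of the fraction field of $A$. If $k$ is $C_i^0$, then $E$ is $C^0_{i+n+m}$. If $k$ is $T^0(\theta)$, then $E$ is $T^0(\theta_{n+m})$.
\end{theorem}

\begin{proof}
The two assertions have the same proof, and we write it for the second. By Lemma \ref{sylow}(b) we may assume that $E$ is the fraction field $K$ of $A$.

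First let $A=R=k[[x_1,\ldots,x_n]]$. We use induction on $n$, the case $n=0$ being the hypothesis. Let $L/K$ be finite, and let $Y\subseteq\bP^{N-1}_L$ be defined by forms of degrees $d_j$ with $N>\sum\theta_n(d_j)$. Write $L=K[t]/(g)$ with $g\in R[t]$ monic, and clear denominators in the forms. Then $Y$ comes from a subscheme $\cY$ of $\bP^{N-1}_{\Lambda[t]/(g)}$ defined by forms of the same degrees, for some finitely generated $\Lambda\subseteq R$. Apply Theorem \ref{prep} to the projective $\Lambda$-scheme $\cY$.

The image of $\varphi$ lies in a subfield $F\subseteq K$ which is finite over $k((x_1,\ldots,x_{n-1}))(x_n)$. By induction and Lemma \ref{sylow}(b), $F$ is $T^0(\theta_n)$. Put $Y_0=\cY\otimes_{\Lambda,\varphi}F$. Its fiber over each residue field $F'$ of $F[t]/(\varphi(g))$ has index one over $F'$. Hence $\ind_FY_0$ divides each $[F':F]$, and so it divides $\deg g$. Therefore
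\[
[L:K]\cdot\ind_LY=\ind_KY=\ind_K(Y_0\otimes_FK)\quad\text{divides}\quad\deg g=[L:K],
\]
which gives $\ind_LY=1$.

Now let $A$ be general. It has the Artin approximation property \cite{popescu}, so its completion $\widehat A$ is a domain. By Cohen's theorem $\widehat A$ is finite over $k[[x_1,\ldots,x_n]]$. Thus its fraction field $\widehat K$ is $T^0(\theta_n)$. Let $Y$ be defined over $K$ by a system in the given range. A closed point of degree $e$ of $Y_{\widehat K}$ gives a monic $g\in\widehat A[t]$ of degree $e$ and a solution over $\widehat A[t]/(g)$ with a coordinate of nonzero norm. Artin approximation gives such data over $A$, so $\ind Y$ divides $e$. Hence $\ind Y=1$. Finally, a finite extension of $K$ is the fraction field of a domain finite over $A$. Such a domain satisfies the same hypotheses as $A$, so the argument applies to it too.
\end{proof}

An algebraically closed field is $T(\theta)$ for the constant function $\theta=1$. This gives the following.

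\begin{corollary}\label{lang}
Let $k$ be algebraically closed of characteristic zero. Forms of degrees $d_1,\ldots,d_s$ in more than $d_1^n+\cdots+d_s^n$ variables over a finite extension of $k((x_1,\ldots,x_n))$ define a projective scheme with a zero-cycle of degree one. \qed
\end{corollary}

\begin{example}
The bound is sharp. For a prime $\ell$, consider the form $\sum x_1^{a_1}\cdots x_n^{a_n}T_a^\ell$ in $\ell^n$ variables, where $0\le a_i<\ell$. Over an extension of $k((x_1))\cdots((x_n))$ of degree prime to $\ell$, the values of the coefficients remain distinct modulo $\ell$ times the value group. So the form has no nontrivial zero there, and the hypersurface has index $\ell$ over $k((x_1,\ldots,x_n))$.
\end{example}

We end with the two invariants that motivate \cite{hhk2,cuong}. The bounds of \cite[Corollary 3.7]{cuong} and \cite{hhk2} concern rings of dimension two.

\begin{corollary}
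Keep the notation of Theorem \ref{main}.

(a) If $k$ is $C_i^0$, then $u(E)\le2^{i+n+m}$. If $k$ is a $p$-adic field, then $u(E)\le2^{n+m+2}$. In particular $u(\bQ_p((x_1,\ldots,x_n)))=2^{n+2}$.

(b) Let $k$ be $C_i^0$, let $s=i+n+m\ge1$ and let $\ell$ be a prime. For every Brauer class $\xi$ over $E$ of $\ell$-power period, $\ind(\xi)$ divides $\per(\xi)^{\ell^{s-1}-1}$.
\end{corollary}

\begin{proof}
(a) By Springer's theorem a quadric of index one has a rational point, which gives the first bound. By Heath-Brown \cite{hb}, $s$ quadratic forms in more than $4s$ variables over a $p$-adic field have a nontrivial zero if the residue field is large enough in terms of $s$. Following Leep \cite{leep}, apply this over unramified extensions, here of two large coprime degrees. It shows that $k$ is $T^0(\theta)$ with $\theta(2)=4$ and $\theta=\infty$ elsewhere, and the second bound follows. For the equality, let $q$ be an anisotropic form of dimension $4$ over $\bQ_p$. Then $q\otimes\langle1,x_1\rangle\otimes\cdots\otimes\langle1,x_n\rangle$ is anisotropic over $\bQ_p((x_1))\cdots((x_n))$.

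(b) The field $E^{(\ell)}$ is $C_s$ and contains the $\ell$-th roots of unity. By Matzri \cite{matzri}, a class of period $\ell$ over such a field is a sum of at most $\ell^{s-1}-1$ symbols of degree $\ell$. Passing to $E^{(\ell)}$ does not change $\ind(\xi)$, so (b) holds for period $\ell$. For period $\ell^e$, first split $\ell^{e-1}\xi$ by a finite extension and use induction on $e$.
\end{proof}

\begin{remark}
Linkage replaces a rational point by a zero-cycle of large degree. So the method does not decide whether $\bC((x_1,\ldots,x_n))$ is itself $C_n$. It shows that the fields $\bC((x_1,\ldots,x_n))^{(\ell)}$ are $C_n$ for all $\ell$. The proofs of Theorems \ref{move} and \ref{cont} use resolution of singularities over $R$, and we make no claim in positive residue characteristic.
\end{remark}

\end{document}
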